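\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pl}{\mathfrak{v}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gA}{\mathsf{A}}
\newcommand{\gB}{\mathsf{B}}
\newcommand{\gC}{\mathsf{C}}
\newcommand{\gD}{\mathsf{D}}

\begin{document}
\title[Arithmeticity of braid group representations]
{On the arithmeticity of braid group representations coming from fusion categories of type $A$}
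\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $N\geq 3$ and $N+k$ is a prime that is large compared to $N$, then the Jones--Wenzl representations attached to the fusion category $SU(N)_k$ have arithmetic images once the number of strands is large enough.
\end{abstract}

\maketitle

\section{Introduction}

The braid group $B_n$ acts on the $n$th tensor power of any object of a braided fusion category, and one would like to know what group this action generates. Naidu and Rowell \cite{NR} predicted that all these groups are finite exactly when the category is weakly integral. Green and Nikshych \cite{GN} established finiteness in the weakly group-theoretical case. Conversely, modular categories that are not weakly integral are now known to produce infinite groups \cite{ABCPT, LR}.

Much less is known about the infinite images. The basic examples are the unitary Jones--Wenzl representations \cite{W}, which come from the vector object of $SU(N)_k$. Freedman, Larsen, and Wang \cite{FLW} found the closures of their images. An image itself is contained in the group of isometries of a Hermitian lattice over a ring of cyclotomic integers. It is called {\em arithmetic} if its index in that group is finite, and {\em thin} if it is Zariski dense of infinite index. Density and surjectivity results, such as those of \cite{FLW, DGS}, do not distinguish between the two cases. The question of which one occurs was raised in \cite{Mc} for the Burau representation and in \cite{FP} for quantum representations. On three strands one gets triangle groups \cite{FK}, which are usually thin. Venkataramana \cite{V} proved that the Burau image at a root of unity is arithmetic for large $n$. His method relies on unipotent elements, and a unitary representation has none.

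In this paper we determine the Jones--Wenzl images, up to finite index, for every $N\geq 3$ and infinitely many levels. Namely, let $r=N+k$ be a prime greater than $(25N4^N)^2$. We prove that for all large $n$ the image of $B_n$ has finite index in the product of the integral unitary groups of all the irreducible Jones--Wenzl representations (Theorem~\ref{main thm}). Thus, these images are cocompact arithmetic lattices of higher rank. Our argument does not cover $N=2$, composite $r$, or small $r$, and we do not estimate the required number of strands.

The proof constructs a subgroup of $B_n$ and a subrepresentation of it in which some elementary braids act by complex reflections and some matrix coefficients can be prescribed exactly. This yields enough reflections to generate a lattice in dimension $12$. We then spread this lattice to the whole space. Several ingredients have precedents. Commutators impose conjunctions of conditions, as in \cite{Ba}. Our way of adding matrix coefficients, and of removing the resulting error terms, is modeled on linear combinations of unitaries \cite{CW} and amplitude amplification \cite{BHMT}. Enlarging a lattice is an instance of Nori's question \cite{CV}, which we treat by strong approximation on quadrics, in the manner of \cite{ER}.

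The paper is organized in the following way.

Section~\ref{sect JW} describes the Jones--Wenzl representations.

Section~\ref{sect arith} collects facts about arithmetic unitary groups. Proposition~\ref{sum} says that lattices in two such groups with a large overlap generate a lattice.

In Section~\ref{sect gates} we find braids that respond only to prescribed axial distances (Proposition~\ref{gates}). They come from a relation that holds at roots of unity and expresses the congruence of a spherical triangle with its mirror image.

The subgroup and the subrepresentation mentioned above are defined in Section~\ref{sect words}. The first lattice is obtained in Section~\ref{sect lattice}.

The main theorem is proved in Section~\ref{sect main}.

Lastly, in Section~\ref{sect example} we apply it to quantum gates without leakage.

\section{Jones--Wenzl representations}
\label{sect JW}

We fix $N\geq 3$ and a prime $r>(25N4^N)^2$, and set
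\[
k=r-N,\qquad q=e^{2\pi i/r},\qquad \zeta=q^{(r+1)/2},\qquad \eps=-q^{-1}.
\]
Let $K=\mathbb{Q}(q)\subset\mathbb{C}$ and $\O=\mathbb{Z}[q]$, and let $K^+$ and $\O^+$ be their real parts. The real place of $K^+$ given by the inclusion in $\mathbb{C}$ will be called {\em standard}. For $d\in\mathbb{Z}/r\mathbb{Z}$ put $\{d\}=\zeta^d-\zeta^{-d}$, and for $d\neq 0$ put
\[
\beta(d)=\frac{\{1\}\{d-1\}}{\{2\}\{d\}}\in\O^+.
\]
We have $\beta(d)+\beta(-d)=1$. An embedding $q\mapsto e^{2i\theta}$ sends $\beta(d)$ to
\begin{equation}
\label{sines}
\frac{\sin\theta\,\sin((d-1)\theta)}{\sin(2\theta)\,\sin(d\theta)}.
\end{equation}

A Young diagram $\lambda$ is {\em admissible} if it has at most $N$ rows and $\lambda_1-\lambda_N\leq k$. The {\em content} $\ct(x)$ of a box is its column number minus its row number. The {\em distance} between two boxes is the distance from the difference of their contents to the nearest multiple of $r$. A {\em word} of shape $\lambda$ is an ordering $w=w_1\cdots w_n$ of the boxes of $\lambda$ in which every initial segment is an admissible diagram. We call $w_i$ and $w_{i+1}$ the {\em pair at position $i$}. Their distance is never $0$, and interchanging them gives a word $s_iw$ unless their distance is $1$.

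Let $V_\lambda$ and $L_\lambda$ be the $K$-span and the $\O$-span of the words of shape $\lambda$. The representation $\rho_\lambda$ of $B_n$ on $V_\lambda$ is defined by
\begin{equation}
\label{action}
\sigma_i=1+(\eps-1)e_i,\qquad e_iw=\beta(d)\,w-\beta(-d)\,s_iw,\qquad d=\ct(w_{i+1})-\ct(w_i),
\end{equation}
where the last term is omitted if $s_iw$ is not a word. It preserves $L_\lambda$. Up to a character and a rescaling of the basis, this is the representation constructed in \cite{W}; see also \cite[Section 2]{FLW}. We will use the following standard properties.

The $\rho_\lambda$ are absolutely irreducible and pairwise non-isomorphic. The restriction of $\rho_\lambda$ to $B_{n-1}$ is decomposed by deleting the last letter. There is an invariant $K$-valued Hermitian form on $V_\lambda$ for which the words are orthogonal and the $e_i$ are orthogonal projections. It is positive definite at the standard place, so every subspace of $V_\lambda$ is non-degenerate. The braid $J_i=\sigma_{i-1}\cdots\sigma_1\sigma_1\cdots\sigma_{i-1}$ multiplies $w$ by $q^{\ct(w_i)+1-i}$.

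We write $\rho_n=\bigoplus_{|\lambda|=n}\rho_\lambda$.

\section{Arithmetic unitary groups}
\label{sect arith}

Let $V$ be a Hermitian space over $K$ that is positive definite at the standard place, and let $L\subset V$ be an $\O$-lattice. For a subspace $U$ we regard $SU(U)$ as an algebraic group over $K^+$ acting trivially on $U^\perp$. Let $\Lambda(U)$ be the group of its rational points preserving $L$. For a non-zero ideal $I\subset\O^+$ let $\Lambda(U,I)$ be the kernel of its action on $L/IL$.

Fix a real place $\pl$ of $K^+$. We say that $U$ has {\em Witt index} $\min(d_+,d_-)$ if its signature at $\pl$ is $(d_+,d_-)$. We need the following results.
\begin{enumerate}
\item[(A1)] If $U$ has Witt index at least $1$, then $\Lambda(U)$ is finitely generated and Zariski dense, and the rational points of $SU(U)$ are dense in its adelic points away from $\pl$. The latter property also holds for an affine quadric $Q(z)=c$, where $c\neq0$ and $Q$ is a non-degenerate quadratic form in at least $4$ variables that is indefinite at $\pl$. See \cite[Chapters 4, 6, 7]{PlR}.
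\end{enumerate}
Now let $U$ have Witt index at least $2$ and let $\Lambda\subset\Lambda(U)$ have finite index.
\begin{enumerate}
\item[(A2)] Every non-central normal subgroup of $\Lambda$ has finite index \cite[Chapter VIII]{M}.
\item[(A3)] Every homomorphism $\Lambda\to PGL_d(\mathbb{C})$, $d\geq 2$, with Zariski dense image is conjugate to one induced by a field embedding $K\to\mathbb{C}$ \cite[Chapter VIII]{M}.
\item[(A4)] The group $\Lambda$ contains some $\Lambda(U,I)$. Indeed, the congruence kernel is central by \cite{R, T}, and then it is trivial by \cite{PR1}, because the group of real points at $\pl$ is not simply connected. See the survey \cite{PR2}.
\end{enumerate}

We also recall two local facts. Let $\p$ be an odd prime of $K^+$ unramified in $K$, and consider a unimodular Hermitian lattice over $\O_\p$ of rank at least $2$.
\begin{enumerate}
\item[(L1)] Its special unitary group is transitive on the vectors of a given unit norm.
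\item[(L2)] If its rank is at least $2d+2$, then any $d$ vectors are orthogonal to a unimodular sublattice of rank $2$. Such a sublattice represents every element of $\O^+_\p$.
\end{enumerate}

\begin{definition}
Let $\Gamma$ be a group of isometries of $L$. A subspace $U$ is {\em full} for $\Gamma$ if $\Gamma\cap\Lambda(U)$ has finite index in $\Lambda(U)$.
\end{definition}

Subspaces and $\Gamma$-translates of a full subspace are full.

\begin{proposition}
\label{sum}
If $U_1$ and $U_2$ are full and $U_1\cap U_2$ has Witt index at least $4$, then $U_1+U_2$ is full.
\end{proposition}
\begin{proof}
Enlarging $U_1\cap U_2$ one dimension at a time inside $U_1$ and inside $U_2$, we reduce to the case when $U_1,U_2$ are distinct hyperplanes in $U=U_1+U_2$. Let $u_1,u_2\in U$ be normal vectors to them and write $u_1=z_1+cu_2$ with $0\neq z_1\in U_2$. By (A4), $\Gamma$ contains $\Lambda(U_1,I)$ and $\Lambda(U_2,I)$ for some $I$. Choose non-zero orthogonal vectors $y_1,y_2,y_3\in U_1\cap U_2$ such that $y_1,y_2$ span a plane $A$ of Witt index $1$, and choose $1\neq h\in\Lambda(A,I)$. By (A2), it suffices to show that
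\begin{equation}
\label{conj}
\gamma h\gamma^{-1}\in\Gamma
\end{equation}
for all $\gamma$ in some $\Lambda(U,I')$. In doing so we may multiply $\gamma$ on the left by elements of $\Gamma\cap\Lambda(U)$. Consider the $K^+$-variety
\[
Z_\gamma=\{z\in U_2\mid \la z,z\ra=\la z_1,z_1\ra,\ \ z+cu_2\perp\gamma A\}.
\]
If $\delta z_1\in Z_\gamma$ for some $\delta\in\Lambda(U_2,I)$, then $\delta^{-1}\gamma A\subset U_1$. Hence $\delta^{-1}\gamma h\gamma^{-1}\delta\in\Lambda(U_1,I)$, and \eqref{conj} holds. We will arrange that such a $\delta$ exists.

Let $Y$ be the span of $u_1,y_1,y_2,u_2+y_3$ and let $Y'=U\cap Y^\perp\subset U_1$. Then $Y'$ has dimension at least $6$ and positive Witt index. The projections of $y_1,y_2,u_2$ to $Y$ are linearly independent, and the projection $u_2'$ of $u_2$ to $Y'$ is non-zero. Let $G_\p$ be the $\p$-adic analogue of $\Lambda(U_2,I)$. Choose a finite set $S$ of primes, including the divisors of $2rI$, outside which $c$ is integral, all the vectors just chosen are integral of unit norm, and all the subspaces just chosen meet $L$ in unimodular lattices.

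The point $z_1$ of $Z_1$ is smooth. So there is a neighborhood $\Omega$ of $1$, in the product of the local groups $SU(U)$ over $S$ and the real places other than $\pl$, with the following properties. For rational $\gamma\in\Omega$, the variety $Z_\gamma$ has a point in $G_\p z_1$ for each $\p\in S$ and a point at each of these real places. It is a translate of a sphere of non-zero radius in a subspace of codimension $2$ in $U_2$. The projections of $\gamma y_1,\gamma y_2,u_2$ to $Y$ are independent.

Take $I'\subset I$ sufficiently divisible by the primes in $S$, and let $\gamma\in\Lambda(U,I')$. By (A1), the groups $\Lambda(U_1,I')$ and $\Lambda(U_2,I')$ generate a dense subgroup of the product of the real groups $SU(U)$ away from $\pl$. So we may assume that $\gamma\in\Omega$.

The vectors $\gamma y_1,\gamma y_2,u_2$ have independent projections to $Y$ modulo all primes of $K$, except those above $S$ and a further finite set $S'$. Multiplying $\gamma$ by $\delta'\in\Lambda(Y',I)$ does not change these projections. By (L1), (L2), and (A1), we can choose $\delta'$ so that $\delta'\gamma\in\Omega$ and, modulo each prime above $S'$, the vector $\delta'^{-1}u_2'$ is outside the span of the projections of $\gamma y_1,\gamma y_2$ to $Y'$. Thus, we may also assume that $\gamma y_1,\gamma y_2,u_2$ are independent modulo every prime not above $S$.

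For $\p\notin S$ the linear equations defining $Z_\gamma$ now have a $\p$-integral solution. By (L2) we can correct its norm, and by (L1) the result lies in $G_\p z_1$. By (A1), $Z_\gamma$ has a rational point $z$ that lies in $G_\p z_1$ for every $\p$. Witt's theorem gives a rational $\delta\in SU(U_2)$ with $\delta z_1=z$. Applying (A1) to the stabilizer $SU(U_1\cap U_2)$ of $z_1$, we can take $\delta\in\Lambda(U_2,I)$.
\end{proof}

\begin{corollary}
\label{blocks}
Let $U$ be a maximal full subspace and suppose that its Witt index is at least $6$. Then distinct $\Gamma$-translates of $U$ are orthogonal. An element of $\Gamma$ whose eigenvalues belong to $\{1,\eps\}$ preserves $U$.
\end{corollary}
\begin{proof}
Let $A$ be a plane of Witt index $1$ in a translate $U'$ and let $h\in\Gamma\cap\Lambda(A)$. Since $U\cap hU\supset U\cap A^\perp$, Proposition~\ref{sum} gives $hU=U$. The group $\Gamma\cap\Lambda(A)$ is irreducible on $A$, so $A\subset U$ or $A\perp U$. Two proper subspaces of $U'$ cannot contain all such planes, so $U'=U$ or $U'\perp U$.

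If an element permutes $d\geq2$ translates cyclically, then it has two eigenvalues with any prescribed $d$th root of unity as their ratio (cf.\ \cite[Lemma 1.2]{FLW}). This is impossible for the spectrum $\{1,\eps\}$, since $\eps\neq-1$.
\end{proof}

\section{Braids that detect distances}
\label{sect gates}

If the pair at position $i$ of a word $w$ has distance $m\geq2$, we call the span of $w$ and $s_iw$ an {\em $m$-block at position $i$}.

\begin{proposition}
\label{gates}
Let $3\leq m<r/2$. There is a normal subgroup of the free group of rank $2$ whose image $H(i,m)$ under evaluation at $(\sigma_i^2,J_i)$ has the following properties for every $i$.
\begin{enumerate}
\item[(i)] It fixes each word whose pair at position $i$ has distance different from $m$ and $2$.
\item[(ii)] It acts on all $m$-blocks at position $i$ by the same matrices of determinant $1$. These matrices are Zariski dense in the product of the special unitary groups of the block over all real places of $K^+$.
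\end{enumerate}
\end{proposition}
\begin{proof}
On an $m$-block let $e=e_i$ and let $\pi$ be the projection to the word with $d\equiv m$ in \eqref{action}. Up to scalars, $\sigma_i^2$ and $J_i$ act by
\[
A=\zeta^{2}(1-e)+\zeta^{-2}e,\qquad B=\zeta^{m}(1-\pi)+\zeta^{-m}\pi.
\]
These are non-commuting elements of $SU(2)$ of prime order $r>5$, so they generate a dense subgroup. Since $(\tr B)^2$ generates $K^+$, Goursat's lemma shows that this subgroup is Zariski dense in the product over all real places. The same then holds for each of its non-scalar normal subgroups.

From $\tr(e\pi)=\beta(m)$ we get
\begin{equation}
\label{trace}
\tr(A^aB^b)=\zeta^{u-v}+\zeta^{v-u}+\beta(m)\{u\}\{v\},\qquad u=2a,\quad v=mb.
\end{equation}
This expression is symmetric in $u$ and $v$, and it equals $\zeta^m+\zeta^{-m}$ when $(u,v)=(2,m)$.

Let $3\leq m'<r/2$ with $m'\neq m$. Choose $a,b$ with $2a\equiv m'$ and $m'b\equiv2\pmod r$. By the symmetry of \eqref{trace}, $A^aB^b$ has trace $\zeta^{m'}+\zeta^{-m'}$ on an $m'$-block. So $(A^aB^b)^r$ is scalar there.

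We claim that it is not scalar on an $m$-block. Otherwise \eqref{trace} equals $\pm(\zeta^c+\zeta^{-c})$ for some $c$, and reduction modulo $1-\zeta$ shows that the sign is $+$. This gives
\[
\{1\}\{m-1\}\{u\}\{v\}=\{2\}\{m\}\Big\{\frac{c+u-v}{2}\Big\}\Big\{\frac{c-u+v}{2}\Big\},\qquad u=m',\quad v=2m/m',
\]
with all arguments in $\mathbb{Z}/r\mathbb{Z}$. By the independence of cyclotomic units \cite[Chapter 8]{Wa}, the numbers $\{d\}$, $1\leq d<r/2$, are multiplicatively independent. So both $\{2\}$ and $\{m\}$ must occur on the left, up to sign. But none of $1,u,v$ is $\pm2$ or $\pm m$, and only one other factor is available. This proves the claim.

For each $m'$ consider the normal subgroup of the free group that is scalar on $m'$-blocks. Take the iterated commutator of these subgroups, and then its derived subgroup. The result satisfies (i). It is dense on an $m$-block, so it satisfies (ii).
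\end{proof}

Order the two words of an $m$-block in either way, and let $h_{11}\in\O$ denote the first diagonal entry of $h\in H(i,m)$. If the block is indefinite at some place, then $|h_{11}|$ is unbounded there, and it exceeds $1$ whenever $h$ is not diagonal.

\begin{lemma}
\label{functional}
Let $\phi:K\to\mathbb{R}$ be a $\mathbb{Q}$-linear map such that $\phi(h_{11}-1)\geq0$ for all $h\in H(i,m)$. Then $\phi$ vanishes on $\{1\}K^+$.
\end{lemma}
\begin{proof}
Write $\phi=\sum_\iota a_\iota\,\iota$, the sum being over the embeddings $\iota:K\to\mathbb{C}$. By Zariski density there is a non-diagonal $h$ such that the conjugates of $x=h_{11}$ are distinct. In particular, they are not real. The average of the matrices $B^jhB^{-j}$ is the diagonal part of $h$. So each power $x^n$ is an average of first diagonal entries of elements of $H(i,m)$, and $\phi(x^n)\geq\phi(1)$.

Suppose that $a_\iota\neq0$ at some indefinite place. The terms of largest modulus in $\phi(x^n)$ add up to $c^n$, $c>1$, times a bounded real sequence with mean zero and positive mean square. Then $\phi(x^n)$ is not bounded below, a contradiction.

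Thus, only the definite places contribute to $\phi$. The group $H(i,m)$ is dense in the product of the groups $SU(2)$ at these places, and $\phi(h_{11})$ is minimal at $h=1$. Differentiating along the diagonal torus shows that all $a_\iota$ are real.
\end{proof}

We write $[g,h]=g^{-1}h^{-1}gh$.

\begin{lemma}
\label{path}
Let $v_0,\dots,v_M$ be non-zero orthogonal vectors. For $1\leq i\leq M$ let $g_i$ be an isometry that acts by a non-diagonal matrix on the span of $v_{i-1},v_i$ and fixes the other $v_j$. Put $h_M=g_M$ and $h_i=[g_i,h_{i+1}]$. Then $v_0$ is not an eigenvector of $h_1$.
\end{lemma}
\begin{proof}
Assume inductively that $v_i$ is not an eigenvector of $h_{i+1}$. Since $h_{i+1}$ fixes $v_{i-1}$, the vector $g_iv_{i-1}$ is not an eigenvector of $h_{i+1}$ either. This means that $v_{i-1}$ is not an eigenvector of $h_i$.
\end{proof}

\section{A subrepresentation with reflections}
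\label{sect words}

Let $\mu$ be the diagram with rows $\mu_p=100N\cdot4^{N-p}$, $1\leq p\leq N$. Note that $r>\mu_1^2$. The distances between the last boxes of its rows are
\[
M_{pp'}=\mu_p-\mu_{p'}+p'-p,\qquad p<p'.
\]
They differ from each other and from $0$ by more than $200N$. Let $x$ be the last box of the first row.

Put $\mu^0=\mu$. For $j\geq1$ we obtain $\mu^j$ from $\mu^{j-1}$ by adding one box $b_j$ to row $j+1$ and then $24$ boxes $c_{j,1},\dots,c_{j,24}$ to row $j+2$, where rows are numbered modulo $N$. We refer to this as {\em stage $j$}. Set $a_1=x$ and $a_{j+1}=b_j$, so that $a_j$ lies in row $j$. Since $N\geq3$, the boxes $a_j,b_j,c_{j,1}$ lie in three different rows. Any $N$ consecutive stages add $25$ boxes to each row, so all distances are periodic in $j$.

\begin{remark}
\label{rows}
Every box of row $p$ that we consider at stage $j$ will be within $50$ columns of $\mu_p+25\lfloor j/N\rfloor$. The distance between two such boxes in rows $p<p'$ is within $100$ of $M_{pp'}$. Hence, it exceeds $2$ and determines the two rows. It changes if one box is moved along its row, or if the two boxes are moved in opposite directions.
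\end{remark}

We now define a set of infinite words. Let $n_j=|\mu^j|$. The {\em $j$th window} consists of the $26$ positions from $n_{j-1}$ to $n_j$, so consecutive windows share one position.

List the boxes of $\mu$ row by row, and then the boxes of stages $1,2,\dots$ in the order in which they were added. The words of {\em level $0$} are this word and those obtained from it by moving $x$ to a later position not exceeding $n_0$. A word of level $j-1$ is {\em ready} if its letter at position $n_{j-1}$ is $a_j$. Dropping the index $j$, its $j$th window then reads
\[
a\,b\,c_1\cdots c_{24}.
\]
The words of {\em level $j$} are obtained from the ready words of level $j-1$ by rearranging this window in any way that keeps the $c_l$ in order and does not begin with $a$. Let $W$ be the span of the words of all levels.

A {\em gate} is a position $i$ together with two boxes. We associate to it the group $H(i,m)$, where $m$ is the distance between the boxes. For each box $y$ of $\mu$ below the first row there is one position at which $x$ and $y$ form a pair in words of level $0$. These are the {\em initial gates}. The {\em gates of stage $j$} are listed below, with positions counted inside the $j$th window.
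\[
\begin{array}{c|c|c|c}
\text{gate}&\text{boxes}&\text{position}&\text{range}\\ \hline
\gA_0&a,\ b&1&\\
\gA_l&a,\ c_l&l+1&1\leq l\leq24\\
\gB_l&b,\ c_l&l&1\leq l\leq24\\
\gC_l&a,\ b&l+1&1\leq l\leq24\\
\gD_l&b,\ c_l&l+1&2\leq l\leq24
\end{array}
\]
Informally, $a$ passes $b$ and some of the $c_l$. Then $b$ catches up with $a$, passes it, and reaches the end of the window, where it starts the next stage.

\begin{lemma}
\label{local}
The group of a gate fixes each word in $W$ whose pair at the position of the gate does not consist of the two boxes of the gate. It preserves $W$.
\end{lemma}
\begin{proof}
No pair in a word of $W$ has distance $2$, so we need only look for pairs having the distance of the gate.

An initial gate has distance greater than $3\mu_2$. A pair at its position that does not contain $x$ has a smaller distance, and a pair that contains $x$ is the pair of the gate.

Consider a gate of stage $j$. For words of level $j$ and ready words of level $j-1$ the first assertion follows from Remark~\ref{rows}. This set of words is closed under the interchanges in the table. Indeed, the only interchanges leading out of it are those of $c_1,a$ at position $1$ and of $b,c_1$ at position $2$.

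In the other words of level less than $j$ the window reads $f\,b\,c_1\cdots c_{24}$, where $f$ is $a_{j-1}$ or $c_{j-1,24}$ (or the last box of $\mu$, if $j=1$). The box $f$ is not in the row of $a$ and is different from $c_1$. By Remark~\ref{rows}, no gate has the right distance.

In a word of level greater than $j$ the window reads $c_1\cdots c_l\,a\,c_{l+1}\cdots c_{24}\,f$, where $l\geq 1$ and $f$ is $b_{j+1}$ or $c_{j+1,1}$. The pairs $c_l,a$ and $a,c_{l+1}$ are one position to the left of their gates. The box $f$ is not in the row of $b$ and is different from $a$ and $c_{24}$. Again no gate has the right distance.
\end{proof}

Let $y$ be a box of $\mu$ below the first row and let $i$ be the position of its initial gate. Let $\xi_y$ span the image of $e_i$ in the plane of the two words moved by this gate. If $y$ is neither first nor last in its row, then in every other word of $W$ the pair at position $i$ consists of consecutive boxes of a row. In this case $\sigma_i$ acts on $W$ as the complex reflection $R_{\xi_y}$, where
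\[
R_\xi(v)=v+(\eps-1)\frac{\la v,\xi\ra}{\la\xi,\xi\ra}\,\xi.
\]

Let $E$ be the span of the twelve orthogonal vectors $\xi_y$ with $y$ in rows $2,3$ and columns $3,5,\dots,13$. Let $P_E$ be the orthogonal projection to $E$. Let $\xi$ be the vector $\xi_y$ for the second box $y$ of row $2$. We scale the form on $W$ so that $\la\xi,\xi\ra=1$.

\begin{definition}
Let $\Delta$ be the group of isometries of $W$ generated by the groups of all gates and the reflections in these thirteen vectors.
\end{definition}

\begin{lemma}
\label{place}
The vector $u_0=P_E\xi$ has norm $\la u_0,u_0\ra=|1-\eps|^{-2}$. There is a real place $\pl$ at which $E$ has signature $(6,6)$ and the blocks of the gate $\gA_0$ of stage $1$ are indefinite.
\end{lemma}
\begin{proof}
Let $y,y'$ be consecutive boxes in the row by row order, at distances $m,m'$ from $x$. The vectors $\xi_y,\xi_{y'}$ have only the word $\cdots y\,x\,y'\cdots$ in common, so
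\begin{equation}
\label{overlap}
\frac{|\la\xi_y,\xi_{y'}\ra|^2}{\la\xi_y,\xi_y\ra\la\xi_{y'},\xi_{y'}\ra}=\beta(m)\beta(-m').
\end{equation}
Within a row we have $m'=m-1$, and the right side is the totally positive number $|1-\eps|^{-2}$. This gives the first claim. It also shows that, at any place, the norms of the $\xi_y$ in one row have a common sign.

Now let $y$ be the last box of row $2$, so that $m=M_{12}$ and $m'=\mu_1+1$. As $r>m^2$, there is a multiple $\theta$ of $\pi/r$ with $\pi/m<\theta<\pi/(m-1)$. Let $\pl$ be given by $q\mapsto e^{2i\theta}$. Since $m<m'<2(m-1)$, the angles $m\theta$, $m'\theta$, $(m'+1)\theta$ lie between $\pi$ and $2\pi$. By \eqref{sines}, the right side of \eqref{overlap} is negative at $\pl$. So rows $2$ and $3$ have opposite signs. The gate $\gA_0$ of stage $1$ has distance $m-1$, and $\beta(1-m)<0$ at $\pl$. A projection in a definite space has no negative diagonal entries, so the block is indefinite.
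\end{proof}

From now on the Witt index refers to this place $\pl$.

\section{Matrix coefficients and the first lattice}
\label{sect lattice}

Let $\Delta_j\subset\Delta$ be generated by the groups of the gates of stages $j,j+1,\dots$. By Lemma~\ref{local}, it fixes the words of level less than $j$, except for the ready words of level $j-1$. For such a ready word $w$ put
\[
Y_j=\left\{\frac{\la gw,w\ra}{\la w,w\ra}-1\ \middle|\ g\in\Delta_j\right\}\subset\O.
\]
This set contains $0$. It does not depend on $w$, and it depends on $j$ only modulo $N$.

For each gate in the table choose an element of its group whose four matrix entries are non-zero, and denote it by the same letter as the gate. We make these choices periodic in $j$.

For $0\leq l\leq24$ let $w^l$ be obtained from $w$ by changing its $j$th window to
\[
b\,c_1\cdots c_l\,a\,c_{l+1}\cdots c_{24},
\]
and let $\pi_l$ be the orthogonal projection to $w^l$. Let $F_w$ be the span of $w,w^0,\dots,w^{24}$.

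\begin{lemma}
\label{attenuate}
There are non-zero $\tau_1,\dots,\tau_{24}\in\O^+$, independent of the choice of the $\gA_l$, with the following property. For any $y_1,\dots,y_{24}\in Y_{j+1}$ there is $T\in\Delta_j$ such that the projection of $Tv$ to $F_w$ is
\[
v+\sum_{l=1}^{24}\tau_l\,y_l\,\pi_lv\qquad\text{for all }v\in F_w.
\]
\end{lemma}
\begin{proof}
Let $g_l\in\Delta_{j+1}$ realize $y_l$. Set
\[
f_l=\gD_{24}\cdots\gD_{l+1}\,\gC_l\,\gB_l\cdots\gB_1,\qquad T_l=f_l^{-1}g_lf_l,\qquad T=T_{24}\cdots T_1.
\]
The vector $f_lw^l$ is a combination of words of level $j$. Exactly one of them is ready, namely the one in which $b$ has moved at every step. Its share of the norm is the product $\tau_l$ of the numbers $1-|h_{11}|^2$ over the factors $h$ of $f_l$. The other words are fixed by $g_l$. Therefore, $\la T_lw^l,w^l\ra=(1+\tau_ly_l)\la w^l,w^l\ra$.

It remains to see that the $T_l$ do not interfere. They all fix $w$ and $w^0$. Consider the words of level at least $j$ that agree with $w$ before the $j$th window and in which exactly $l$ of the boxes $c_{j,1},\dots,c_{j,24}$ precede $a$. Let $Z_l^-$ and $Z_l^+$ be the spans of those in which $b$ comes before $a$ and after $a$, respectively. Then $T_l$ preserves $Z_l^-\oplus Z_l^+$, and $w^l\in Z_l^-$ is the only word of $F_w$ in this space. For $l'\neq l$ the gate $\gC_{l'}$ is trivial on it, so $f_{l'}$ preserves both summands. Hence, $T_{l'}$ is trivial on $Z_l^-$ and preserves $Z_l^+$. The lemma follows.
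\end{proof}

Write $Y=Y_2$.

\begin{corollary}
\label{sums}
The elements $\gA_0$ can be chosen so that there is a non-zero $t\in\O^+$, with $|t|>1$ at $\pl$, having the following property. For every $C\geq1$ there is a non-zero $\kappa\in\O^+$ such that
\[
\kappa\sum_{j\geq0}t^j(y_{j,1}+\dots+y_{j,C})\in Y
\]
whenever the $y_{j,i}$ belong to $Y$ and almost all of them vanish.
\end{corollary}
\begin{proof}
Let $f=\gA_{24}\cdots\gA_0$. The vector $fw\in F_w$ involves every $w^l$. Considering $f^{-1}Tf$, we get
\[
Y_j\supset t_{j,1}Y_{j+1}+t_{j,2}Y_{j+1},
\]
where $t_{j,l}$ is $1-|(\gA_0)_{11}|^2$ times a non-zero element of $\O^+$ independent of $\gA_0$. Going through one period gives $Y\supset tY+t'Y$, where
\[
t=t_{2,1}t_{3,1}\cdots t_{N+1,1},\qquad t'=t_{2,2}t_{3,1}\cdots t_{N+1,1}.
\]
By Lemma~\ref{place}, we can choose $\gA_0$ at the stages $j\equiv1$ so that $|t|>1$ at $\pl$.

Iterating the inclusion, we see that $Y$ contains every finite sum $t'\sum_jt^jy_j$ with $y_j\in Y$. Given $z_1,\dots,z_C\in Y$, take $y_j=t^{C-j}z_j\in Y$ to get $t^Ct'(z_1+\dots+z_C)\in Y$. So $\kappa=t^Ct'^2$ works.
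\end{proof}

Let $\Sigma$ be the set of real places at which $|t|<1$. We have $\pl\notin\Sigma$, and $|t|>1$ at all real places outside $\Sigma$. Let $E_\Sigma$ be the product of the completions of $E$ at the places in $\Sigma$. We call the vectors in the orbit $\Delta\xi$ {\em roots}. The reflection in a root belongs to $\Delta$.

\begin{proposition}
\label{prescribe}
There are an $\O$-lattice $L'$ of full rank in $E$ and a neighborhood $\mathcal{B}'$ of $0$ in $E_\Sigma$ such that every vector in $u_0+(L'\cap\mathcal{B}')$ is the projection of a root to $E$.
\end{proposition}
\begin{proof}
Take $j=1$ and let $F$ be the sum of $F_w$ and the span of the words of level $0$. The initial gates and the gates $\gA_l$ of stage $1$ preserve $F$. They act there on the planes spanned by consecutive words of a single chain. So their groups generate a group $G$ whose image in $SU(F\otimes\mathbb{C})$ is dense. For $f\in G$ and $T$ as in Lemma~\ref{attenuate}, we have
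\begin{equation}
\label{linear}
P_E(f^{-1}Tf\xi)=u_0+\sum_{l=1}^{24}y_l\,\omega_l,\qquad \omega_l=\tau_lP_Ef^{-1}\pi_lf\xi.
\end{equation}
If $\eta_l$ is a unit vector along $f^{-1}w^l$, then $\omega_l=\tau_l\la\xi,\eta_l\ra P_E\eta_l$. Since $\dim F>37$, any $24$ sufficiently short vectors in the complex span of $E$ and $\xi$ are the projections of an orthonormal family. Since $\xi\notin E$ and $G$ is dense, we can fix $f$ so that the $\omega_l$ form a real basis of $E\otimes\mathbb{C}$. They are then a basis of $E$ over $K^+$.

By Lemma~\ref{functional}, applied to the gate $\gA_0$ of stage $2$, a real functional on $E\otimes_{\mathbb{Q}}\mathbb{R}$ that is non-negative on all the sets $Y\omega_l$ must vanish. So finitely many elements of these sets span $E$ with non-negative rational coefficients. The additive monoid they generate is a group of full rank. Let $L''$ be an $\O$-lattice of full rank contained in it.

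Let $\mathcal{B}$ be an open ball about $0$ in $E_\Sigma$. We claim that there is a finite set of digits $D\subset L''$ such that each $z\in L''\cap\mathcal{B}$ is a finite sum $\sum_jt^jd_j$ with $d_j\in D$. As $\pl\notin\Sigma$, every coset of $tL''$ in $L''$ is dense in $E_\Sigma$. By compactness, finitely many sets $d+t\mathcal{B}$, with $d$ in a given coset, cover $\mathcal{B}$. Collect these $d$ over all cosets. Then every $z\in L''\cap\mathcal{B}$ can be written as $d+tz'$ with $z'\in L''\cap\mathcal{B}$. Repeat this step. At the places outside $\Sigma$ division by $t$ is a contraction, so we eventually reach a fixed bounded subset of $L''$. This subset is finite, and adding it to $D$ proves the claim.

There is $C$ such that each digit has the form $\sum_lz_l\omega_l$, where $z_l$ is a sum of $C$ elements of $Y$. By Corollary~\ref{sums}, for $z\in L''\cap\mathcal{B}$ we have $\kappa z=\sum_ly_l\omega_l$ with $y_l\in Y$. In view of \eqref{linear}, we can take $L'=\kappa L''$ and $\mathcal{B}'=\kappa\mathcal{B}$.
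\end{proof}

The roots just constructed have uncontrolled components orthogonal to $E$. One more reflection removes them.

\begin{proposition}
\label{first}
The subspace $E$ is full for $\Delta$.
\end{proposition}
\begin{proof}
The product $P\in\Delta$ of our twelve commuting reflections is $\eps$ on $E$ and $1$ on $E^\perp$. Let $\psi$ be a root whose projection $u$ to $E$ has norm $|1-\eps|^{-2}$. Then
\[
\la P\psi,\psi\ra=1+\frac{\eps-1}{|1-\eps|^2}=\frac1{1-\eps},\qquad\text{so}\qquad R_\psi P\psi=P\psi-\psi=(\eps-1)u.
\]
Thus, $(\eps-1)u$ is a root. In particular, $v=(\eps-1)u_0$ is a root.

Let $G_\Sigma$ be the product of the real groups $SU(E)$ over $\Sigma$. By Proposition~\ref{prescribe}, there are an ideal $I$ and an open neighborhood $\Omega$ of $1$ in $G_\Sigma$ such that $\gamma v$ is a root for all $\gamma\in\Lambda(E,I)\cap\Omega$. Let $\Delta'\subset\Delta\cap\Lambda(E,I)$ be generated by the corresponding commutators $R_{\gamma v}R_v^{-1}$.

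By (A1), $\Lambda(E,I)$ is dense in $G_\Sigma$. So the closure of $\Delta'$ contains $R_{\gamma v}R_{\gamma'v}^{-1}$ for all $\gamma,\gamma'\in\Omega$. Its Lie algebra contains $\mathrm{Ad}(\gamma)(1-\mathrm{Ad}\,R_v)\mathfrak{g}$ for $\gamma\in\Omega$, where $\mathfrak g$ is the Lie algebra of $G_\Sigma$. These subspaces span an ideal that meets every simple factor. As $G_\Sigma$ is connected, $\Delta'$ is dense in it.

Given any $\gamma\in\Lambda(E,I)$, choose $\delta\in\Delta'$ with $\delta\gamma\in\Omega$. Then $\delta\gamma v$ is a root, and hence so is $\gamma v$. Therefore, $\Delta$ contains $R_{\gamma v}R_v^{-1}$ for all $\gamma\in\Lambda(E,I)$. These elements generate a non-central normal subgroup of $\Lambda(E,I)$, and (A2) applies.
\end{proof}

\section{The arithmeticity result}
\label{sect main}

The group $\Delta\cap\Lambda(E)$ is finitely generated, so finitely many stages suffice to produce it. Fix a positive multiple $j_0$ of $N$ that exceeds all of them. Put $\lambda=\mu^{j_0}$ and $n=|\lambda|$. Let $\Delta^0\subset B_n$ be generated by the thirteen elementary braids and the groups of the initial gates and of the gates of stages up to $j_0$. It preserves the subspace $W^0\subset V_\lambda$ spanned by the truncated words of level at most $j_0$, and $E$ is full for its action on $W^0$.

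So far we know nothing about the action of these braids on the rest of $V_\lambda$, or on other diagrams. The next two results remedy this.

\begin{proposition}
\label{one label}
The space $V_\lambda$ is full for $\rho_\lambda(B_n)$.
\end{proposition}
\begin{proof}
Let $v_0$ be the word of level $0$ in which $x$ has not moved. Perform the interchanges given by the initial gates, in order, and then, at each stage, those given by
\[
\gA_0,\ \gA_1,\ \gB_1,\ \gC_1,\ \gD_2,\ \dots,\ \gD_{24}.
\]
This gives distinct words $v_0,\dots,v_M\in W^0$. Choose non-diagonal elements $g_1,\dots,g_M$ in the groups of these gates. By Lemma~\ref{local} they satisfy the hypothesis of Lemma~\ref{path}. Define $h_i$ as there. We claim that $h_1$ fixes every other word of shape $\lambda$.

Let $p_i$ be the least position of $g_i,\dots,g_M$, and call the part of a word beginning at position $p_i$ its {\em $i$-tail}. We show by descending induction that $h_i$ fixes all words whose $i$-tail differs from those of $v_{i-1},\dots,v_M$. For $i=M$ this follows from Remark~\ref{rows}. If $p_i=p_{i+1}$, the span of the words with the listed tails is preserved by $g_i$ and $h_{i+1}$. The latter is trivial on its complement, and so is $h_i$.

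Otherwise $p_i=p_{i+1}-1$. Let $u,u'$ be the pair of $v_i$ at position $p_i$, in this order. A word moved by $h_{i+1}$ has at this position a pair $z,f$. Here $f$ begins one of the listed $(i+1)$-tails, and $z$ is the last box of a row in the diagram formed by the first $p_i$ letters of $v_i$. The element $h_{i+1}$ does not change $z$. It is enough to show that $g_i$ fixes all these words when $z\neq u$, for then $h_i$ is trivial on them and we can conclude as before.

Suppose that $g_i$ belongs to a stage, or to the last initial gate. By Remark~\ref{rows}, the distance between $z$ and $f$ is not $2$. It could equal that of the gate only if $z$ were in the row of $u'$ and $f$ in the row of $u$. But then $z$ is to the left of $u'$ and $f$ is to the right of $u$, so the distances differ.

For the other initial gates $u'=x$. Let $m>3\mu_2$ be the distance of the gate. The box $z$ ends a row above that of $u$, and $f$ is either $x$ or the successor of $u$ in the row by row order. If $f=x$, then the distance from $z$ to $f$ is $1$ or lies strictly between $2$ and $m$. If $f\neq x$ and $z$ is below the first row, it again lies strictly between $2$ and $m$. If $f\neq x$ and $z$ is in the first row, it is $m-2$ when $f$ is in the row of $u$, and greater than $m$ otherwise. This completes the induction. The $1$-tails are preceded only by boxes of the first row, whose order is forced. The claim follows.

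Let $U\supset E$ be a maximal full subspace for the action of $\Delta^0$ on $W^0$. By Corollary~\ref{blocks}, the thirteen reflections preserve $U$. The group of a gate has connected closure on $W^0$ and permutes the finitely many translates of $U$, so it preserves $U$ too. Hence, $U$ contains the space $F$ from the proof of Proposition~\ref{prescribe}. It therefore contains $v_0$, and then $v_1,\dots,v_M$ in turn.

Thus, the normal closure of $h_1$ in $\Delta^0$ acts trivially on the orthogonal complement of $U$ in $V_\lambda$. It acts on $U$ with determinant $1$, and not by scalars. By (A2), $U$ is full for $\rho_\lambda(B_n)$. By Corollary~\ref{blocks}, a maximal full subspace of $V_\lambda$ containing $U$ is preserved by all $\sigma_i$. Since $\rho_\lambda$ is irreducible, it equals $V_\lambda$.
\end{proof}

\begin{lemma}
\label{separate}
For every admissible $\nu\neq\lambda$ with $n$ boxes, the kernel of $\rho_\nu$ does not act by scalars on $V_\lambda$.
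\end{lemma}
\begin{proof}
Assume that it does. Let $X(\nu)=\{\nu_p-p\}_{1\leq p\leq N}\subset\mathbb{Z}/r\mathbb{Z}$.

Fix $p<p'$. In a word of shape $\lambda$, let the last box of row $p$ pass the last $N$ boxes of row $p'$, using the last $N$ positions. The distances involved are $M_{pp'},\dots,M_{pp'}+N-1$. By Lemma~\ref{path}, an iterated commutator $h$ of elements of the corresponding groups $H(i,m)$ is not scalar on $V_\lambda$.

Suppose that no distance between points of $X(\nu)$ is within $2N$ of $M_{pp'}$. Then these groups act on $V_\nu$ only through $2$-blocks. Join two words if they span a $2$-block at one of the last $N$ positions. On a connected component in which some position does not occur, $h$ is trivial. If all positions occur, then the last $N+1$ letters are linked by steps of distance $2$, so modulo $r$ their contents differ by even integers of absolute value at most $2N$. This is impossible, because two of these letters are neighbors in a row. So $\rho_\nu(h)=1$, against our assumption.

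Therefore, the $\binom N2$ distances in $X(\nu)$ are within $2N$ of the $\binom N2$ numbers $M_{pp'}$, one for each. None of them is $2$. The group $H(n-1,M_{pp'})$ is not scalar on $V_\lambda$, so these distances are exactly the $M_{pp'}$.

All of them are less than $r/4$, so we may regard $X(\nu)$ as a set of integers. Exactly $N-1$ distances exceed $3\mu_2$, and the rest are at most $\mu_2$. Hence, being within $\mu_2$ is an equivalence relation on $X(\nu)$, with classes of sizes $1$ and $N-1$. The second class lies on one side of the first, at distances $M_{1p}$ from it. It follows that $X(\nu)=c\pm X(\lambda)$ for some $c$.

If the sign is $+$, comparing the sums of the two sets gives $c\equiv0$. The integers $\nu_p-p$ are $N$ consecutive elements of the preimage of $X(\nu)$ in $\mathbb{Z}$, so they are determined by their sum. Thus, $\nu=\lambda$.

If the sign is $-$, consider the groups $H(n-3,M_{12}-1)$ and $H(n-2,M_{13}-1)$. Let $z_p$ be the last box of row $p$ of $\lambda$ and let $z$ be the left neighbor of $z_1$. Lemma~\ref{path}, applied to words ending in
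\[
z\,z_2\,z_3\,z_1,\qquad z_2\,z\,z_3\,z_1,\qquad z_2\,z_3\,z\,z_1,
\]
shows that the commutator of the two groups is not scalar on $V_\lambda$. Label the rows of $\nu$ by the corresponding points of $X(\lambda)$. Because of the reflection, the distance $M_{1p}-1$ occurs among the last four letters of a word only if they include a box of row $1$ and two boxes of row $p$. Four letters cannot do this for both $p=2$ and $p=3$. So the two groups commute on $V_\nu$, a contradiction.
\end{proof}

Let $U(L_\nu)$ denote the group of isometries of the Hermitian lattice $L_\nu$.

\begin{theorem}
\label{main thm}
Let $N\geq3$ and let $r=N+k$ be a prime greater than $(25N4^N)^2$. For all sufficiently large $n$, the group $\rho_n(B_n)$ has finite index in
\[
\prod_{\nu}U(L_\nu),
\]
where $\nu$ runs over the admissible diagrams with $n$ boxes.
\end{theorem}
\begin{proof}
Call an admissible diagram $\nu$ {\em good} if $V_\nu$ has Witt index at least $6$ and is full for the image of the whole representation $\rho_{|\nu|}$. Determinants of elements of $U(L_\nu)$ are roots of unity in $K$, so it suffices to prove that all large diagrams are good.

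We use the following criterion. Suppose that $V_\nu$ has Witt index at least $6$ and is full for the image of $\rho_\nu$. Suppose also that, for every other diagram $\nu'$ of the same size, $\ker\rho_{\nu'}$ is not scalar on $V_\nu$. Then $\nu$ is good. Indeed, by (A1) and (A2), a normal subgroup of the braid group that is not scalar on $V_\nu$ has an image of finite index. If two normal subgroups have this property, then so does their commutator, and hence their intersection. Apply this to the kernels.

By Proposition~\ref{one label} and Lemma~\ref{separate}, $\lambda$ is good.

Let $\nu^-$ be good and let $\nu$ be an admissible diagram obtained by adding a box to it. The subspace $V_{\nu^-}\subset V_\nu$ is full for the image of $\rho_\nu$. By Corollary~\ref{blocks} and irreducibility, so is $V_\nu$. Let $\nu'\neq\nu$ have the same size. If $\nu'$ does not contain $\nu^-$, the braids on $|\nu^-|$ strands that act only on $V_{\nu^-}$ lie in $\ker\rho_{\nu'}$, so this kernel is not scalar on $V_\nu$.

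Now let $\nu'\supset\nu^-$, so that $V_{\nu'}$ is full for the image of $\rho_{\nu'}$. Suppose that $\ker\rho_{\nu'}$ is scalar on $V_\nu$. By (A3), there is an embedding $\iota:K\to\mathbb{C}$ such that $\rho_\nu$ and $\iota\rho_{\nu'}$ are projectively equivalent on a normal subgroup of finite index. By Zariski density they are so on the whole braid group. Thus, $\rho_\nu\cong\chi\otimes\iota\rho_{\nu'}$ for a character $\chi$. Comparing the eigenvalues of $\sigma_1$ leaves two cases. In the first, $\iota(\eps)=\eps$ and $\chi=1$, so $\nu=\nu'$. In the second, $\iota(\eps)=\eps^{-1}$ and $\chi(\sigma_i)=\eps$. Some word of shape $\nu'$ begins with $N+1$ boxes of the first row, so it is fixed by $\sigma_1,\dots,\sigma_N$. Then $V_\nu$ has a vector on which $\sigma_1,\dots,\sigma_N$ act by $\eps$. This requires a column of $N+1$ boxes, which is not admissible. Hence, $\nu$ is good.

Finally, every admissible $\nu$ with at least $N(\lambda_1+k)$ boxes has $\nu_N\geq\lambda_1$. It can be reached from $\lambda$ through admissible diagrams: complete $\lambda$ to a rectangle, add full columns, and then fill in the rows from the top. So $\nu$ is good.
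\end{proof}

\begin{remark}
By level-rank duality \cite[Section 3]{FLW}, the theorem also holds for $SU(r-N)$ at level $N$.
\end{remark}

\begin{corollary}
For $N,r,n$ as in Theorem~\ref{main thm}, the kernel of $\rho_n$ on the pure braid group $P_n$ is not contained in the subgroup generated by the center and the $r$th powers of Dehn twists.
\end{corollary}
\begin{proof}
Otherwise, forgetting all but three strands would map $\rho_n(P_n)$ onto the $(r,r,r)$ triangle group, which has a subgroup of finite index with infinite abelianization. This contradicts Theorem~\ref{main thm} and (A2).
\end{proof}

\section{Example: Quantum gates without leakage}
\label{sect example}

In topological quantum computation a register is encoded in a group of strands with trivial total charge. For $SU(N)_k$ this is the space $V_\nu$, where $\nu$ is a rectangle with $N$ rows and $m$ columns. Two registers occupy the subspace
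\[
Q\cong V_\nu\otimes V_\nu\subset V_{2\nu}
\]
spanned by the words passing through $\nu$. A braid is {\em leakage-free} if it preserves $Q$. The density theorem of \cite{FLW} provides entangling braids that preserve $Q$ approximately. Whether this can be done exactly is the subject of \cite{CTVWW}, where a negative answer is conjectured for Fibonacci qubits. For our categories the answer is positive.

\begin{proposition}
Let $N$ and $r$ be as in Theorem~\ref{main thm} and let $m$ be large. There are finitely many braids in $B_{2mN}$ that preserve $Q$, act trivially on its orthogonal complement, and generate a dense subgroup of $SU(Q\otimes\mathbb{C})$. In particular, there are leakage-free entangling braids.
\end{proposition}
\begin{proof}
For large $m$ the space $Q$ contains a copy of $V_\lambda$, so it has positive Witt index. By (A1), every subgroup of finite index in $\Lambda(Q)$ is finitely generated and dense in $SU(Q\otimes\mathbb{C})$. By Theorem~\ref{main thm}, the image of $B_{2mN}$ contains such a subgroup.
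\end{proof}

\end{document}
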